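\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\Lc}{\mathcal L}\newcommand{\E}{\mathcal E}\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}\newcommand{\K}{\mathcal K}\newcommand{\Ic}{\mathcal I}
\newcommand{\bj}{\mathbf j}\newcommand{\be}{\mathbf e}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\sgn}{\operatorname{sgn}}
\numberwithin{equation}{section}

\begin{document}

\title{Positive topological entropy for Hamiltonian PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cubic Schr\"odinger equation of order $2p\geq4$ on the circle, focusing or defocusing, has compact invariant sets of small solutions of finite energy on which the flow has positive topological entropy. Every bi-infinite sequence in three symbols is the itinerary of a solution. The equation contains no parameter, forcing or damping. The proof uses neither KAM theory nor Diophantine conditions: all the Fourier modes are given a positive amplitude, and the orbits are found by minimizing an action. The main step is a shadowing theorem for convex Hamiltonians whose constants do not depend on the number of degrees of freedom.
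\end{abstract}

\section{Introduction}

Since the works of Kuksin \cite{K87} and of Craig and Wayne \cite{CW93}, the study of recurrent motions in Hamiltonian PDEs has been mostly a study of invariant tori. Bambusi and Bardelle \cite{BB09} showed that, for commuting Hamiltonians, a strong nonresonance condition can replace KAM theory, and that some resonant tori persist. Tori of infinite dimension have recently been constructed for equations without external parameters \cite{BGR24,BP26}. On all these sets the motion is almost periodic.

In finite dimension, tori are only one half of the picture of a nonintegrable system. Near its resonances there are invariant sets which carry a symbolic dynamics and have positive entropy. It is natural to ask whether the same holds for a Hamiltonian PDE on a compact domain.

The obstacle is the presence of infinitely many elliptic directions. A chaotic motion of finitely many modes has continuous spectrum. It forces the other modes at their own frequencies, and no nonresonance condition can prevent this. For this reason the known results on conservative semilinear equations hold for a finite time. The closest one is due to Giuliani, Guardia, Martin and Pasquali \cite{GGMP21}. For wave, beam and Hartree equations on $\T^2$ they construct solutions which follow a horseshoe of a resonant model for a finite number of symbols, with an amplitude that has to decrease as this number grows. See \cite{BGGH25} for the Kirchhoff equation. Chaos for all times is known in the presence of damping and forcing \cite{HM81,BC02}, and in equations that contain a finite dimensional invariant subsystem, such as the Euler equation on suitable manifolds of high dimension \cite{TdL22}. The infinite cascades of \cite{Ch26} are also controlled for all times, but they describe an escape to high frequencies.

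In the present paper we prove the existence of chaos for all times in the equation
\begin{equation}\label{nls}
iu_t=(-\partial_x^2)^pu+\varsigma|u|^2u\ ,\qquad x\in\T=\R/2\pi\Z\ ,\quad \varsigma=\pm1\ ,
\end{equation}
for every integer $p\geq2$. The case $p=2$ is the fourth order NLS (see e.g. \cite{OT17}). The case $p=1$ is completely integrable. We know of no earlier proof of positive entropy for an autonomous, scalar, local semilinear Hamiltonian PDE on a compact domain.

The idea is to give up keeping the high modes at rest. We give each of them an amplitude which is large with respect to the forcing it receives. The mode then behaves as a rotator with a twist, and along an orbit which minimizes the action its amplitude cannot drift, whatever the spectrum of the forcing. The chaotic motion takes place on twelve modes, arranged along the edges of a tetrahedron. Their resonant interaction is that of four pendula subject to one linear constraint, and the minimizers of this model can follow any monotone path along a cubic lattice.

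Several ingredients are classical. The bound on the momenta of minimizers goes back to Bernstein and Katok \cite{BK87} and Mather \cite{Ma91}; here it is applied to each mode on its own scale. Minimizers which follow a network of curves appear in Hedlund's example \cite{He32,Le97}, and chains of homoclinics were constructed variationally in \cite{BR98}. The normal form is obtained by Treschev's continuous averaging \cite{TZ10}. The use of the largest indices of a monomial, after cancelling the actions, follows Bourgain \cite{Bo05}. Six wave resonances were used to produce beating solutions in \cite{GT12}.

The method needs strong dispersion and gives solutions of finite regularity. It does not cover the wave and beam equations considered in \cite{BB09}.

Section \ref{stat} contains the result on \eqref{nls} and the abstract theorem from which it follows. The abstract theorem is proved in Section \ref{proofs} and applied to \eqref{nls} in Section \ref{appl}.

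\section{Statement of the main result}\label{stat}

Given a word $w\in\{1,2,3\}^{\Z}$, define the vertices $v_i\in2\pi\Z^3$ by
$$v_0=0\ ,\qquad v_{i+1}=v_i+2\pi\be_{w_i}\ ,$$
and let $\Sigma_w\subset\R^3$ be the union of the edges $[v_i,v_{i+1}]$. We say that a curve $\alpha:\R\to\R^3$ \emph{follows $w$ with precision $\eta$ and delay $T_*$} if $\dist(\alpha(t),\Sigma_w)\leq\eta$ for all $t$, and there are times $t_i$ such that
$$t_0=0\ ,\qquad 0<t_{i+1}-t_i\leq T_*\ ,\qquad |\alpha(t_i)-v_i|\leq\eta\ ,\qquad \forall i\in\Z\ .$$

Write $u=\sum u_je^{ijx}$ and $\jp j=1+|j|$. Equation \eqref{nls} defines a local flow on $H^\sigma(\T)$ for $\sigma>1/2$, and its energy space is $H^p$. Fix
\begin{equation}\label{srange}
p+\tfrac12<s<2p(p-1)\ .
\end{equation}
In Subsection \ref{modes} we choose four disjoint triples of integers $A_0,\dots,A_3$, with union $\M$, and positive numbers $\bar a_j$, $j\in\M$. They depend only on $p$. For $\epsilon>0$ put
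\begin{equation}\label{amp}
a_j=\epsilon\bar a_j\quad(j\in\M)\ ,\qquad a_j=\epsilon^{5/4}\jp j^{-s}\quad(j\notin\M)\ ,
\end{equation}
and consider the three angles
\begin{equation}\label{angles}
\alpha_k(u)=\varsigma\arg\Big(-\varsigma\prod_{j\in A_k}u_j\overline{u_{-j}}\Big)\ ,\qquad k=1,2,3\ .
\end{equation}

\begin{theorem}\label{main}
Let $p\geq2$, $\varsigma=\pm1$, and let $s$ satisfy \eqref{srange}. For every $\eta\in(0,1)$ there exist $\epsilon_*,C>0$ with the following property. For every $0<\epsilon<\epsilon_*$ and every $w\in\{1,2,3\}^\Z$ there is a solution $u$ of \eqref{nls}, defined for all times, such that
\begin{itemize}
\item[1.] $\frac12a_j\leq|u_j(t)|\leq2a_j$ for all $j\in\Z$ and $t\in\R$;
\item[2.] a continuous determination of $\alpha(u(t))$ follows $w$ with precision $\eta$ and delay $C\epsilon^{-3}$.
\end{itemize}
\end{theorem}

Let $\K_\epsilon$ be the set of the initial data of all the global solutions which satisfy item 1.

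\begin{corollary}\label{entropy}
Let $1/2<\sigma<s-1/2$ and let $\epsilon$ be small. Then $\K_\epsilon$ is a compact invariant subset of $H^\sigma$, contained in a ball of radius $C\epsilon$, and the topological entropy of the flow on $\K_\epsilon$ is at least $c\epsilon^3$, with $c>0$.
\end{corollary}

\begin{remark}
One can take $\sigma=p$, or any $\sigma<2p(p-1)-1/2$. By the variational principle $\K_\epsilon$ carries an ergodic invariant probability measure of positive entropy. Almost every solution, with respect to this measure, is recurrent and is not almost periodic. Considering functions of one variable, one gets the same conclusions on $\T^d$.
\end{remark}

We come to the abstract result. Let $\Ic$ be a finite set. The coordinates are $q=(\alpha,\theta)\in\R^3\times\T^\Ic$ and the conjugate momenta are $P=(\xi,y)\in\R^3\times\R^\Ic$. We always write $\alpha_0:=\alpha_1+\alpha_2+\alpha_3$. Consider
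\begin{equation}\label{ham}
H=Q(\xi)-U(\alpha)+\sum_{\nu\in\Ic}\Big(\omega_\nu y_\nu+\frac{y_\nu^2}{2m_\nu}\Big)+\E(q,P)\ ,
\end{equation}
where $\omega\in\R^\Ic$ is arbitrary and
$$Q(\xi)=\tfrac12|\xi|^2-\tfrac18(\xi_1+\xi_2+\xi_3)^2\ ,\qquad U(\alpha)=\sum_{k=0}^3(1-\cos\alpha_k)\ .$$
The function $\E$ is smooth on the domain
\begin{equation}\label{dom}
|\xi|\leq R\ ,\qquad|y_\nu|\leq R\rho_\nu\quad(\nu\in\Ic)\ ,
\end{equation}
with $\rho_\nu>0$. On this domain we assume the following.

\smallskip
{\it\noindent(A.1) $1\leq m_\nu\leq M$ for all $\nu$, and $\sum_\nu\rho_\nu\leq\mu$.

\smallskip
\noindent(A.2) $|\partial_{\theta_\nu}\E|\leq\rho_\nu^2$ for all $\nu$.

\smallskip
\noindent(A.3) $|\E|$, $|\partial_\alpha\E|$, the Euclidean norm of $\partial_P\E$ and the Euclidean operator norm of $\partial_P^2\E$ are at most $\mu$.}

\begin{remark}
By (A.2), a resonance involving the angle $\theta_\nu$ has width of order $\rho_\nu$ at most. Resonances are allowed. We only require the domain \eqref{dom} to be wider than they are.
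\end{remark}

\begin{theorem}\label{abs}
For every $M\geq1$ and $\eta\in(0,1)$ there exist $R,\mu,T_*>0$ such that the following holds. If (A.1)--(A.3) are satisfied, then for every word $w$ the Hamiltonian \eqref{ham} has an orbit which stays in \eqref{dom} for all times, and whose component $\alpha$ follows $w$ with precision $\eta$ and delay $T_*$.
\end{theorem}

The constants do not depend on $\Ic$, $\omega$ or $(\rho_\nu)$.

\section{Proofs}\label{proofs}

In this section we prove Theorem \ref{abs}. Here $C$ denotes absolute constants, and $C_R$ constants which depend only on $R$. The number $R\geq50M$ is fixed in Lemma \ref{mom}, and then $\mu$ is taken small.

\subsection{The model}

Put $S(t)=2|\sin(t/2)|$. The Lagrangian of $Q-U$ is
$$\Lc(\alpha,\dot\alpha)=\frac12\sum_{k=0}^3\big(\dot\alpha_k^2+S(\alpha_k)^2\big)\ .$$
Define $f(\alpha)=\sum_{k=0}^3\int_0^{\alpha_k}S$. This is a Lipschitz function with $f(v_i)=16i$, and along any curve
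\begin{equation}\label{calib}
\Lc_\pm:=\Lc\mp\frac{d}{dt}f(\alpha)=\frac12\sum_{k=0}^3\big(\dot\alpha_k\mp S(\alpha_k)\big)^2\geq0\ .
\end{equation}
Let $\V_w$ be the set of the points at distance at most $1$ from $\Sigma_w$. For $\alpha\in\V_w$ let $D(\alpha)$ be its distance from the set of the vertices $v_i$. Notice that a point of $2\pi\Z^3$ at distance less than $2\pi$ from $\Sigma_w$ is one of these vertices.

\begin{lemma}\label{model}
Let $\beta:\R\to\V_w$ be locally $H^1$. Assume that, for all $t'<t''$,
\begin{equation}\label{limineq}
\int_{t'}^{t''}\Lc(\beta,\dot\beta)\,dt\leq|f(\beta(t''))-f(\beta(t'))|+C\big(D(\beta(t'))+D(\beta(t''))\big)\ .
\end{equation}
Then $\beta(\R)\subset\Sigma_w$.
\end{lemma}

\proof Inequality \eqref{limineq} says that
$$\min_\pm\int_{t'}^{t''}\Lc_\pm\,dt\leq C\big(D(\beta(t'))+D(\beta(t''))\big)\ .$$
Since $D$ is bounded, one of the functions $\Lc_\pm$ is integrable on $\R$. Hence the translates $\beta(\cdot+t)$, taken modulo $2\pi\Z^3$, accumulate as $t\to\infty$, and as $t\to-\infty$, on solutions of $\dot\beta_k=\pm S(\beta_k)$. Every such solution tends to a point of $2\pi\Z^3$. Therefore $\liminf D(\beta(t))=0$ at both ends of $\R$.

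Using \eqref{limineq} again, we see that one of the functions $\Lc_\pm$ vanishes identically. So $\dot\beta_k=\pm S(\beta_k)$ for $k=0,\dots,3$, with a common sign, and consequently
$$S(\beta_1+\beta_2+\beta_3)=S(\beta_1)+S(\beta_2)+S(\beta_3)\ .$$
One has $S(a+b)\leq S(a)+S(b)$, with strict inequality if $S(a)S(b)\neq0$. Thus at most one of $\beta_1,\beta_2,\beta_3$ is not in $2\pi\Z$. It follows that $\beta$ either rests at a lattice point or runs through a whole open edge of the lattice. In the second case both endpoints belong to $\V_w$, so they are consecutive vertices of $\Sigma_w$.\qed

\subsection{Constrained minimizers}

Multiply $\E$ by a cutoff function of $\xi/R$, equal to $1$ for $|\xi|\leq R/2$ and to $0$ near $|\xi|=R$. Now $H$ is defined for all $\xi\in\R^3$, assumption (A.2) still holds, and (A.3) holds with $C\mu$ in place of $\mu$. In particular $\partial_P^2H\geq1/(8M)$ for small $\mu$.

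Take $0<\kappa\leq\min_\nu\rho_\nu$ and define
\begin{equation}\label{lag}
L(q,\dot q)=\max\big\{P\cdot\dot q-H(q,P):\ \xi\in\R^3,\ |y_\nu|\leq R\rho_\nu\big\}+\kappa|\dot\theta-\omega|^2\ .
\end{equation}
The last term only serves to make $L$ coercive. The maximum is attained at a unique point $P=P(q,\dot q)$. Hence $L$ is of class $C^1$ and convex in $\dot q$, with
\begin{equation}\label{der}
\partial_qL=-\partial_qH(q,P)\ ,\qquad\lambda:=\partial_{\dot q}L=\big(\xi,\ y+2\kappa(\dot\theta-\omega)\big)\ .
\end{equation}
The uniform convexity of $H$ gives
\begin{equation}\label{smooth}
L(q,\dot q+\zeta)\leq L(q,\dot q)+\lambda\cdot\zeta+5M|\zeta|^2\ .
\end{equation}
Choosing $y=0$ in \eqref{lag} we get the first of the inequalities below. The second one follows from (A.1), since $\kappa\,\#\Ic\leq\mu$:
\begin{equation}\label{bounds}
\begin{aligned}
L&\geq\Lc+\kappa|\dot\theta-\omega|^2-C\mu\ ,\\
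L&\leq\Lc+C_R\mu\qquad\text{if }|\dot\theta_\nu-\omega_\nu|\leq\pi\text{ for all }\nu\ .
\end{aligned}
\end{equation}
Put $E=\sqrt\mu$, and take $\mu$ so small that the errors in \eqref{bounds} are at most $E/2$. Given a large integer $n$, minimize
$$\int_0^T\big(L(q,\dot q)+E\big)\,dt$$
over all $T>0$ and all $H^1$ curves such that
$$\alpha(0)=v_{-n}\ ,\qquad\alpha(T)=v_n\ ,\qquad\alpha([0,T])\subset\V_w\ .$$
There is no condition on $\theta$. By \eqref{bounds} and convexity, a minimizer exists. We fix one.

\begin{lemma}\label{comp}
For every $\vartheta\in(0,1]$ there is $T_\vartheta\geq1$, depending only on $\vartheta$, such that the following holds. Let $0\leq t'<t''\leq T$ and $\Delta=|f(\alpha(t''))-f(\alpha(t'))|$. Then
\begin{multline}\label{key}
\int_{t'}^{t''}\Lc\,dt+\frac E2(t''-t')\\
\leq\Delta+C\big(D(\alpha(t'))+D(\alpha(t''))\big)+C(1+\Delta)(\vartheta+ET_\vartheta)\ .
\end{multline}
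\end{lemma}

\proof The separatrix $\dot\alpha_k=S(\alpha_k)$ crosses an edge with action $16$. By truncating it, we can cross any edge, in either direction, in a time $T_\vartheta$ and with action at most $16+\vartheta$. Any point $\alpha\in\V_w$ can be joined to a vertex at distance at most $CD(\alpha)$, inside $\V_w$, in time $2$ and with action at most $CD(\alpha)$.

In this way we join $\alpha(t')$ to $\alpha(t'')$ through two vertices and the edges between them. The number of these edges is at most
$$\tfrac1{16}\big(\Delta+CD(\alpha(t'))+CD(\alpha(t''))\big)\ .$$
The new piece lasts more than one unit of time. So we can choose on it a constant velocity $\dot\theta$, with $|\dot\theta_\nu-\omega_\nu|\leq\pi$, which leads from $\theta(t')$ to $\theta(t'')$ in $\T^\Ic$.

By \eqref{bounds}, $L+E\leq\Lc+2E$ on the new piece, while $L+E\geq\Lc+E/2$ on the old one. Minimality gives \eqref{key}.\qed

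\medskip
Taking $\vartheta=1$ we obtain
\begin{equation}\label{crude}
\int_{t'}^{t''}\Lc\,dt+\frac E2(t''-t')\leq C(1+\Delta)\ .
\end{equation}
If $t''-t'\leq1$, then $\Delta\leq C\|\dot\alpha\|_{L^2(t',t'')}$, and therefore
\begin{equation}\label{h1}
\int_{t'}^{t''}|\dot\alpha|^2\,dt\leq C\ .
\end{equation}
In particular $T\to\infty$ as $n\to\infty$.

\subsection{The constraints are not active}

\begin{lemma}\label{tube}
If $\mu$ is small enough, depending only on $M$, $R$ and $\eta$, then $\dist(\alpha(t),\Sigma_w)\leq\eta/3$ for $1/\mu\leq t\leq T-1/\mu$.
\end{lemma}

\proof Otherwise there is a sequence of systems with $\mu\to0$, and of words, minimizers and times for which the inequality fails. Translate these times to $0$, and translate each curve by a vertex, so that $\alpha(0)$ stays bounded. Along a subsequence the shifted words converge to a word $w$. By \eqref{h1} the curves converge, locally uniformly and weakly in $H^1_{\rm loc}$, to a curve $\beta:\R\to\V_w$ with $\beta(0)\notin\Sigma_w$.

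Pass to the limit in \eqref{key} by lower semicontinuity, and then let $\vartheta\to0$. We obtain \eqref{limineq}, in contradiction with Lemma \ref{model}.\qed

\begin{lemma}\label{mom}
Let $R$ be large enough, depending only on $M$, and let $n$ be large. Then for almost every $t\in[1/\mu,T-1/\mu]$ one has $|\xi|\leq R/3$ and $|y_\nu|<R\rho_\nu$ for all $\nu$. Moreover
\begin{equation}\label{almost}
\dot q=\partial_PH(q,P)\ ,\qquad\dot\lambda=-\partial_qH(q,P)\ ,\qquad\max_\nu|\lambda_\nu-y_\nu|\leq2\kappa\ .
\end{equation}
\end{lemma}

\proof By Lemma \ref{tube} the curve can be varied freely on this interval. So the Euler--Lagrange equation holds there, and by \eqref{der} this is the second equation in \eqref{almost}. It gives $|\dot\xi|\leq C$. Since $\xi$ is free in \eqref{lag}, we also have $\dot\alpha=Q'(\xi)+O(\mu)$. Together with \eqref{h1} this yields $|\xi|\leq C$, and we choose $R\geq\max(3C,50M)$.

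Fix $\nu$ and write $\rho=\rho_\nu$. The equation for $\theta_\nu$ holds on the whole of $[0,T]$, so $|\dot\lambda_\nu|\leq\rho^2$ by (A.2). Suppose that $\lambda_\nu>40M\rho$ at some time. For large $n$ this time belongs to an interval $J\subset[0,T]$ of length $1/\rho$. On $J$ one has $\lambda_\nu\geq(40M-1)\rho$.

Subtract $2\pi\rho$ from $\dot\theta_\nu$ on $J$. After $J$ the angle $\theta_\nu$ has changed by $2\pi$, so the curve in $\T^\Ic$ is modified only on $J$. We estimate the effect of the change of velocity by \eqref{smooth}, and then that of the change of position by (A.2). The action varies by at most
$$-2\pi(40M-1)\rho+5M(2\pi)^2\rho+2\pi\rho<0\ .$$
This is impossible. The same argument applies to $-\lambda_\nu$, and so $|\lambda_\nu|\leq40M\rho$.

If $y_\nu=R\rho$, the maximality in \eqref{lag} gives $\dot\theta_\nu\geq\partial_{y_\nu}H\geq\omega_\nu-1$. Then $\lambda_\nu\geq R\rho-2\kappa>40M\rho$, a contradiction. The value $-R\rho$ is excluded in the same way. So the maximum in \eqref{lag} is interior, and $\dot q=\partial_PH$. In particular $|\dot\theta_\nu-\omega_\nu|\leq1$, which gives the last inequality in \eqref{almost}.\qed

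\subsection{End of the proof of Theorem \ref{abs}}

For $|i|\leq n/2$ let $t_i$ be the first time at which $\alpha_0=2\pi i$. By \eqref{h1}, for large $n$ these times lie in $[1/\mu,T-1/\mu]$, and their distance from the ends of this interval tends to infinity with $n$.

The function $\alpha_0$ is the arc length along $\Sigma_w$. Hence Lemma \ref{tube} gives $|\alpha(t_i)-v_i|\leq\eta$. By \eqref{crude},
$$0<t_{i+1}-t_i\leq C/E=:T_*\ .$$
Translate $t_0$ to $0$, and let $n\to\infty$ and $\kappa\to0$. By Lemma \ref{mom} the curves $(q,\lambda)$ are uniformly Lipschitz. A subsequence converges locally uniformly, together with each of the times $t_i$. By \eqref{almost} the limit is an orbit of $H$. It lies in \eqref{dom} and satisfies $|\xi|\leq R/3$, so it does not see the cutoff.\qed

\section{Application to the Schr\"odinger equation}\label{appl}

The mass $\mathfrak m=\sum|u_j|^2$ is conserved. We put $u_j=e^{-2i\varsigma\mathfrak mt}z_j$, which changes neither $|u_j|$ nor the angles \eqref{angles}. To write the resulting equation we need some notation.

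We consider tuples $\bj=(j_1,\dots,j_{2n})$, with signs $\iota_i=1$ for $i\leq n$ and $\iota_i=-1$ for $i>n$. All tuples have zero momentum, namely $\sum\iota_ij_i=0$. Put
$$z_\bj=z_{j_1}\cdots z_{j_n}\bar z_{j_{n+1}}\cdots\bar z_{j_{2n}}\ ,\qquad\Omega(\bj)=\sum\iota_ij_i^{2p}\ ,$$
$$J(\bj)=\max\jp{j_i}\ ,\qquad\ell(\bj)=\sum\iota_i\be_{j_i}\ .$$
A \emph{pair} consists of two entries with the same value and opposite signs. A monomial is \emph{resonant} if $\Omega=0$.

Equation \eqref{nls} becomes $i\dot z_j=\partial H/\partial\bar z_j$, with $H=H_2+Z+\varsigma F$ and
$$H_2=\sum j^{2p}|z_j|^2\ ,\qquad Z=-\frac\varsigma2\sum|z_j|^4\ ,\qquad F=\frac12\sum z_\bj\ .$$
The last sum is over the tuples of length four without pairs. The Poisson bracket is $\{g,h\}=-i\sum(\partial_{z_j}g\,\partial_{\bar z_j}h-\partial_{\bar z_j}g\,\partial_{z_j}h)$.

Until the last subsection we work with the Galerkin truncation $|j|\leq N$, with $N$ large. \emph{Constants may depend on $p$ and $s$, but not on $N$.} We put $\|z\|=\sup\jp j^s|z_j|$. Since $s>1$, the usual convolution estimate gives
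\begin{equation}\label{conv}
\sum_{\bj\ni j}\prod_{i=1}^{2n}\jp{j_i}^{-s}\leq C^n\jp j^{-2s}\ .
\end{equation}
By \eqref{srange} we can fix $\delta\in(0,1)$ such that
\begin{equation}\label{gamma}
\gamma:=\delta(2p-2)>\max\Big(\frac sp,\ 1+\frac s{2p}\Big)\ .
\end{equation}

\subsection{Normal form}

\begin{lemma}\label{nf}
For every $\tau\geq2$ there is a canonical map $\Phi$, defined for $\|z\|^2\leq1/(C\tau)$, such that $\|\Phi(z)-z\|\leq C\tau\|z\|^3$ and
$$H\circ\Phi=H_2+Z+W\ ,\qquad W=\sum_{n\geq2}\sum_\bj c(\bj)z_\bj\ ,$$
\begin{equation}\label{coef}
|c(\bj)|\leq C^n\tau^{n-2}e^{-\tau|\Omega(\bj)|/2}J(\bj)^{-\gamma}\ .
\end{equation}
The quartic part of $W$ has no resonant monomials. The resonant part of degree six is the resonant part of $\sum_j\partial_{z_j}F\,\partial_{\bar z_j}\tilde F$, where $\tilde F$ is obtained by multiplying each monomial of $F$ by $(1-e^{-2\tau|\Omega|})/\Omega$.
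\end{lemma}

\proof The indices of a monomial of $F$ have the form $j+a$, $j+b$, $j$, $j+a+b$, with $ab\neq0$. For such a monomial
$$|\Omega|=2p(2p-1)|ab|\int_0^1\!\!\int_0^1(j+ax+by)^{2p-2}\,dx\,dy\ .$$
All norms on the affine functions of $(x,y)$ are equivalent. Therefore
\begin{equation}\label{gap}
|\Omega|\geq C^{-1}J^{2p-2}\qquad\text{on the monomials of }F\ .
\end{equation}

Let functions of $\Omega$ act on Hamiltonians by multiplying the coefficients. We solve, degree by degree, the equation
$$\partial_tG=-|\Omega|G+\{G,\chi\}\ ,\qquad\chi=i\sgn(\Omega)G\ ,\qquad G(0)=Z+\varsigma F\ .$$
Here $t\in[0,\tau]$ is an auxiliary time. Since $\{H_2,\chi\}=-|\Omega|G$, the equation reads $\partial_t(H_2+G)=\{H_2+G,\chi\}$. The quartic part of $G$ is $Z+\varsigma e^{-t|\Omega|}F$.

Take coefficients which are symmetric in the first $n$ and in the last $n$ indices. We claim that there are $K$ and $B$ such that the coefficients of degree $2n$ of $G-Z$ are bounded by
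\begin{equation}\label{ind}
Kn^{-3}(Bt)^{n-2}e^{-t|\Omega|/2}\min\big(1,(tJ^{2p-2})^{-\delta}\big)\ .
\end{equation}
For $n=2$ this follows from \eqref{gap}. For large $K$ the coefficients of $Z$ obey the same bound without the last factor.

Consider the bracket of two terms of degrees $2n'$ and $2n''$, with $n'+n''=n+1$. The contracted index is determined by the momentum. So each coefficient of the bracket is at most $2n'n''$ times the largest product of two coefficients which contributes to it. In such a product $\Omega=\Omega'+\Omega''$.

Moreover, the largest index of the resulting monomial occurs in a factor which does not come from $Z$. Indeed $\chi$ contains no monomial of $Z$, and the only index of a monomial of $Z$ is the contracted one. Thus the last factor of \eqref{ind} is inherited by the bracket.

We now use Duhamel's formula and the inequalities $\sum_{n'+n''=n+1}(n'n'')^{-2}\leq Cn^{-2}$ and
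$$\int_0^tr^{n-3}\min\big(1,(rX)^{-\delta}\big)\,dr\leq\frac{t^{n-2}}{n-2-\delta}\min\big(1,(tX)^{-\delta}\big)\ .$$
They give \eqref{ind} for $n\geq3$, provided $B$ is large.

By \eqref{ind} and \eqref{conv} the series converge for $\|z\|^2\leq1/(C\tau)$, and the vector field of $\chi$ has norm at most $C\|z\|^3$. Let $\Phi^{-1}$ be the time $\tau$ map of the flow of $-\chi$. Then $H\circ\Phi=H_2+G(\tau)$, and \eqref{coef} follows.

Finally, the bracket of $Z$ with the quartic part of $\chi$ has no resonant monomials. So the resonant part of degree six of $\partial_tG$ is that of
$$\sum_j\partial_{z_j}F\ \partial_{\bar z_j}\big(2\sgn(\Omega)e^{-2t|\Omega|}F\big)\ .$$
Integrating in $t$ we get the last assertion.\qed

\medskip
The next lemma is the point where the strong dispersion is used. It says that the terms which can change $|z_j|^2$ are not larger than the term $|z_j|^4$ which produces the twist, as far as the decay in $j$ is concerned.

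\begin{lemma}\label{count}
For every $j$ and every $n\geq2$,
$$\sum_{\bj:\ \ell_j(\bj)\neq0}J(\bj)^{-\gamma}e^{-|\Omega(\bj)|/2}\prod_{i=1}^{2n}\jp{j_i}^{-s}\leq C^n\jp j^{-4s}\ .$$
\end{lemma}

\proof Removing a pair changes neither $\Omega$ nor $\ell$, and does not increase $J$. Choosing the positions of the removed entries and summing over their values costs a factor $C^n$. So we may consider only tuples without pairs. They have at least four entries, not all zero.

Relabel the entries, keeping their signs, so that $|j_1|\geq\dots\geq|j_4|$ are the four largest. This costs a factor $n^C$. The momentum gives $|j_2|\geq|j_1|/2n$. Put $d=|j_1|-|j_2|$. We claim that
\begin{equation}\label{four}
\jp d\jp{j_1}^{2p-1}\leq n^C\jp\Omega\jp{j_4}^{2p}\ .
\end{equation}

We first prove this with $j_3$ in place of $j_4$. If $\iota_1=\iota_2$ or $d\neq0$, then
$$C^{-1}\jp d\jp{j_1}^{2p-1}\leq|\iota_1j_1^{2p}+\iota_2j_2^{2p}|\leq|\Omega|+2nj_3^{2p}\ .$$
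Otherwise $\iota_2=-\iota_1$ and $j_2=-j_1$, and the momentum gives $|j_3|\geq|j_1|/n$. This proves \eqref{four} when $|j_3|\leq8n|j_4|$.

If $|j_3|>8n|j_4|$, then $|\iota_1j_1+\iota_2j_2+\iota_3j_3|<|j_3|/4$. Hence $\iota_1j_1$ and $\iota_2j_2$ have opposite signs, and $d\geq\frac34|j_3|>0$. It follows that
\begin{align*}
|\Omega|+2nj_4^{2p}&\geq j_1^{2p}-j_2^{2p}-j_3^{2p}\\
&\geq d|j_1|^{2p-1}+(2p-1)d|j_2|^{2p-1}-j_3^{2p}\geq d|j_1|^{2p-1}\ ,
\end{align*}
and \eqref{four} is proved. Consequently, for $i=3,4$,
\begin{equation}\label{j34}
\jp{j_i}^{-s}\leq n^C\jp\Omega^C\jp d^{-s/2p}\jp{j_1}^{-s+s/2p}\ .
\end{equation}
The powers of $\jp\Omega$ are absorbed by $e^{-|\Omega|/4}$.

Suppose that all the entries but two are fixed. The momentum determines one of these two in terms of the other. Since they do not form a pair, $\Omega$ is a nonconstant integer polynomial of degree at most $2p$ in the remaining one. So \emph{the sum of $e^{-|\Omega|/4}$ over any two entries is bounded by a constant}.

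The entries other than $j_1,\dots,j_4$ and $j$ will be summed freely, at the cost of $C^n$. We omit the factors $C^n$ and distinguish three cases, according to the position of $j$.

If $j$ is $j_1$ or $j_2$, use \eqref{j34} for $i=3,4$ and sum over $(j_3,j_4)$. We are left with $\sum_d\jp d^{-s/p}\jp j^{-4s+s/p-\gamma}$. This is at most $C\jp j^{-4s}$, since $s>p$ and $\gamma>s/p$.

If $j$ is $j_3$ or $j_4$, use \eqref{j34} for the other of these two entries, and sum over that entry and $j_2$. We are left with
$$\jp j^{-s}\sum_{|j_1|\geq|j|}\jp{j_1}^{-3s+s/2p-\gamma}\ ,$$
which is at most $C\jp j^{-4s}$ by \eqref{gamma}.

If $j$ is one of the smaller entries, sum over $j_2,j_3,j_4$ as in the first case. We are left with $\jp j^{-s}\sum_{|j_1|\geq|j|}\jp{j_1}^{-4s}\leq C\jp j^{-4s}$.\qed

\subsection{The resonant modes}\label{modes}

Given integers $r_0<r_1<r_2<r_3$, put $j_{ab}=r_a-r_b$. The oriented faces of a tetrahedron define the triples
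$$A_0=\{j_{12},j_{23},j_{31}\}\ ,\qquad A_1=\{j_{03},j_{32},j_{20}\}\ ,$$
$$A_2=\{j_{01},j_{13},j_{30}\}\ ,\qquad A_3=\{j_{02},j_{21},j_{10}\}\ .$$
Each of them has zero sum. Hence $\prod_{j\in A_k}z_j\bar z_{-j}$ has zero momentum and is resonant. Put $\ell^{(k)}=\sum_{j\in A_k}(\be_j-\be_{-j})$. If the twelve numbers $j_{ab}$ are distinct, then
\begin{equation}\label{gram}
\sum_{k=0}^3\ell^{(k)}=0\ ,\qquad|\ell^{(k)}|^2=6\ ,\qquad\ell^{(k)}\cdot\ell^{(k')}=-2\quad(k\neq k')\ .
\end{equation}

\begin{lemma}\label{res}
One can choose $r_0,\dots,r_3$ in such a way that the $j_{ab}$ are distinct and the following holds.
\begin{itemize}
\item[1.] A resonant monomial of degree six in the modes of $\M=\bigcup A_k$ has $\ell=0$ or $\ell=\pm\ell^{(k)}$.
\item[2.] The coefficient of $\prod_{j\in A_k}z_j\bar z_{-j}$ in $W$ is real and equals $\Gamma_k+O(e^{-\tau})$, with $\Gamma_k>0$ independent of $\tau$ and $N$.
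\end{itemize}
\end{lemma}

\proof Let $A=\{b_1,b_2,b_3\}$ be one of the triples. By Lemma \ref{nf}, a contribution to the coefficient comes from a monomial $z_{b_i}z_{b_{i'}}\bar z_{-b_k}\bar z_j$ of $\tilde F$. Here $\{i,i',l\}=\{1,2,3\}$ and $j=b_k-b_l$. Each of the two differentiated quartic polynomials gives a factor $2$. So, up to $O(e^{-\tau})$, the coefficient is
\begin{equation}\label{six}
\Gamma(A)=4\sum_{l=1}^3\frac1{b_i^{2p}+b_{i'}^{2p}-b_l^{2p}}+8\sum_{k<l}\frac1{(b_k+b_l)^{2p}-(b_k-b_l)^{2p}}\ .
\end{equation}
The first sum corresponds to $k=l$, and the second one to $k\neq l$. This expression is homogeneous of even degree.

Evaluate it on $\{1,t,-1-t\}$, and let $t\to0^+$. With $X=(1+t)^{2p}-1$, the first sum is
$$\frac{2t^{2p}}{t^{4p}-X^2}+\frac1{2+X-t^{2p}}\ ,$$
which tends to $1/2$ because $p\geq2$. The second sum is
$$\frac1{(1+t)^{2p}-(1-t)^{2p}}+\frac1{1-(1+2t)^{2p}}+\frac1{t^{2p}-(2+t)^{2p}}\ ,$$
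which tends to $\frac{2p-1}{4p}-4^{-p}>0$. So $\Gamma>0$ for small $t$.

Consider the open cone where the ratios $(r_1-r_0)/(r_2-r_1)$ and $(r_2-r_1)/(r_3-r_2)$ are positive and small. There the $j_{ab}$ are distinct, and each $A_k$ is a multiple of $\{1,t,-1-t\}$ with a small $t>0$. Thus item 2 holds in this cone.

We come to item 1. Let $\ell=(\ell_{ab})\neq0$ be an integer vector with $\sum|\ell_{ab}|\leq6$. Suppose that the equations
$$\sum\ell_{ab}(r_a-r_b)^{2p}=0\ ,\qquad\sum\ell_{ab}(r_a-r_b)=0$$
hold identically in $r$. The six polynomials $(r_a-r_b)^{2p}$, $a<b$, are linearly independent, so $\ell_{ba}=-\ell_{ab}$. The second identity then says that $\ell$ is a cycle on the edges of the tetrahedron. It has length at most three, so $\ell=\pm\ell^{(k)}$.

Each of the finitely many other vectors $\ell$ is resonant only for $r$ in a proper algebraic cone. We choose an integer point of the open cone outside all of these.\qed

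\medskip
For $j\in A_k$ with $-j\in A_{k'}$ we define $\bar a_j=(\Gamma_k\Gamma_{k'})^{-1/4}$. Then $a_j=a_{-j}$, and
\begin{equation}\label{Lambda}
\Lambda:=2\Gamma_k\prod_{j\in A_k}a_j^2=2\epsilon^6(\Gamma_0\Gamma_1\Gamma_2\Gamma_3)^{-1/2}
\end{equation}
does not depend on $k$.

\subsection{Verification of the assumptions}

Take $\tau=(\log\epsilon)^2$, and introduce action angle variables for all the modes by
$$z_j=\sqrt{I_j}\,e^{i\varsigma\phi_j}\ ,\qquad\tfrac12a_j^2\leq I_j\leq2a_j^2\ .$$
On this set $\|z\|\leq C\epsilon$ and $I_j\geq C^{-1}\epsilon^{5/2}\jp j^{-2s}$. Let $W_\M$ be the resonant part of degree six of $W$ in the modes of $\M$.

\begin{lemma}\label{est}
For small $\epsilon$ the following estimates hold, with Euclidean norms in \eqref{e3}:
\begin{gather}
|W-W_\M|+\sum_{j\in\M}|\partial_{\phi_j}(W-W_\M)|\leq C\tau\epsilon^{25/4}\ ,\label{e1}\\
|\partial_{\phi_j}W|\leq C\tau\epsilon^{25/4}\jp j^{-4s}\qquad(j\notin\M)\ ,\label{e2}\\
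|\partial_IW|\leq C\tau\epsilon^{7/2}\ ,\qquad\|\partial_I^2W\|\leq C\tau\epsilon\ .\label{e3}
\end{gather}
\end{lemma}

\proof By \eqref{coef}, a nonresonant monomial carries an extra factor $e^{-\tau/4}$, which is smaller than any power of $\epsilon$. This applies in particular to all the quartic ones. For the higher degrees we use $\sum_{n\geq3}C^n\tau^{n-2}\epsilon^{2n}\leq C\tau\epsilon^6$, the terms with $n\geq4$ contributing $O(\tau^2\epsilon^8)$. A monomial which contains a mode outside $\M$ gains a factor $\epsilon^{1/4}$. This proves \eqref{e1} and, with Lemma \ref{count}, also \eqref{e2}.

By \eqref{coef} and \eqref{conv},
$$|\partial_{I_j}W|\leq C\tau\epsilon^6\jp j^{-2s-\gamma}/I_j\leq C\tau\epsilon^{7/2}\jp j^{-\gamma}\ .$$
Since $\gamma>1$, the first inequality in \eqref{e3} follows.

For the Hessian, write each monomial as a product of actions times a monomial $z_{\bj'}$ without pairs, and differentiate twice in a direction $\zeta$.

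Suppose first that one derivative falls on a factor $I_j$, and the other one on the mode $k$ in the remaining factor. This factor has zero momentum, so \eqref{conv} applies to it. Since $J^{-\gamma}\leq(\jp j\jp k)^{-\gamma/2}$, all such terms add up to at most
$$C\tau\epsilon^6\epsilon^{-5}\sum_{j,k}(\jp j\jp k)^{-\gamma/2}|\zeta_j||\zeta_k|\leq C\tau\epsilon|\zeta|^2\ .$$

If both derivatives fall on $z_{\bj'}$, the result is bounded by $2n|z_\bj|\sum_{j\in\bj'}\zeta_j^2/I_j^2$. Every $j\in\bj'$ has $\ell_j(\bj)\neq0$. By Lemma \ref{count} these terms add up to at most
$$C\tau\epsilon^6\sum_j\jp j^{-4s}\zeta_j^2/I_j^2\leq C\tau\epsilon|\zeta|^2\ .\eqno\qed$$

\medskip
In the variables $(\phi,I)$ the equations of $H\circ\Phi$ are $\dot\phi=\partial_I\mathcal H$, $\dot I=-\partial_\phi\mathcal H$, with
$$\mathcal H=-\varsigma\sum j^{2p}I_j+\tfrac12|I|^2-\varsigma W\ .$$
For $k=1,2,3$ put $\alpha_k=\ell^{(k)}\cdot\phi+\frac\pi2(1+\varsigma)$. These are the angles \eqref{angles} of $z$. By \eqref{gram}, the relation
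$$-\varsigma\cos(\ell^{(k)}\cdot\phi)=\cos\alpha_k$$
holds for $k=0$ as well as for $k=1,2,3$.

Let $V$ be the span of the vectors $\ell^{(k)}$. Choose an orthogonal basis $(b_\nu)_{\nu\in\Ic}$ of $V^\perp$, formed by nine integer vectors supported in $\M$ and by the vectors $\be_j$, $j\notin\M$. Define $\theta_\nu=b_\nu\cdot\phi/|b_\nu|^2$. Every function of $z$ is $2\pi$-periodic in each $\theta_\nu$. With $h=\sqrt{\Lambda/8}$, define the momenta by
$$I-(a_j^2)_j=h\Big(\sum_{k=1}^3\xi_k\ell^{(k)}+\sum_\nu y_\nu\frac{b_\nu}{|b_\nu|^2}\Big)\ .$$
In the time $8ht$, the variables $(\alpha,\theta,\xi,y)$ obey the equations of the Hamiltonian $\mathcal H/\Lambda$.

The vectors $(j^{2p})_j$ and $(a_j^2)_j$ are even in $j$, and thus orthogonal to $V$. So $-\varsigma\sum j^{2p}I_j+\frac12|I|^2$ contains no term linear in $\xi$. By \eqref{gram}, $|\sum\xi_k\ell^{(k)}|^2=16Q(\xi)$. Therefore, up to a constant, $\mathcal H/\Lambda$ has the form \eqref{ham}, with
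$$m_\nu=8|b_\nu|^2\ ,\qquad\E=U(\alpha)-\varsigma W/\Lambda+{\rm const}\ .$$
In particular $M$ depends only on $p$. Let $R,\mu,T_*$ be given by Theorem \ref{abs} for this $M$ and for the precision $\eta/2$. With a large constant $C$, define
$$\rho_\nu=C\tau^{1/2}\epsilon^{1/8}\jp j^{-2s}\quad\text{if }b_\nu=\be_j,\ j\notin\M\ ,\qquad\rho_\nu=C\tau^{1/2}\epsilon^{1/8}\quad\text{otherwise}\ .$$
Assumption (A.1) holds for small $\epsilon$.

Since $h$ is of order $\epsilon^3$, on the domain \eqref{dom} one has $|I_j-a_j^2|\leq C_R\epsilon^{1/2}a_j^2$ for all $j$. So Lemma \ref{est} applies there. By Lemma \ref{res} and \eqref{Lambda}, $W_\M$ does not depend on $\theta$, and
$$-\varsigma W_\M/\Lambda=-U(\alpha)+{\rm const}+O(\epsilon^{1/2})\ ,$$
with the same bound for the derivatives of the error with respect to $\alpha$.

Now \eqref{e1} and \eqref{e2} give (A.2). They also show that $\E$ and $\partial_\alpha\E$ tend to zero with $\epsilon$, for a suitable choice of the constant in $\E$. By \eqref{e3},
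$$|\partial_P\E|\leq C\tau\epsilon^{1/2}\ ,\qquad\|\partial_P^2\E\|\leq C\tau\epsilon\ .$$
Hence (A.3) holds for $\epsilon<\epsilon_*$, with $\epsilon_*$ independent of $N$.

\subsection{End of the proof of Theorem \ref{main}}

Fix $w$. Theorem \ref{abs} gives an orbit of $H\circ\Phi$ with $\frac12a_j^2\leq I_j\leq2a_j^2$, whose angles follow $w$ with precision $\eta/2$ and delay $T_*/8h\leq C\epsilon^{-3}$.

The map $\Phi$ moves $z_j$ by at most $C\tau\epsilon^3\jp j^{-s}\leq C\tau\epsilon^{7/4}a_j$. So the image of this orbit is a solution $z^N$ of the truncated equation which satisfies items 1 and 2 of the theorem, for $|j|\leq N$.

For each $j$ the functions $z_j^N$ are Lipschitz, uniformly in $N$. Along a subsequence they all converge locally uniformly, together with the times $t_i$. Since $\sum a_j<\infty$, we can pass to the limit in the equation by dominated convergence. Items 1 and 2 are preserved in the limit, and $u_j=e^{-2i\varsigma\mathfrak mt}z_j$ solves \eqref{nls}.\qed

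\medskip
\noindent{\it Proof of Corollary \ref{entropy}.} The set $\K_\epsilon$ is invariant by definition. By \eqref{amp} it is relatively compact in $H^\sigma$, and contained in a ball of radius $C\epsilon$. The limiting argument just used shows that it is closed.

The angles \eqref{angles} are uniformly continuous on $\K_\epsilon$. So there is $r>0$ such that two points of $\K_\epsilon$ at distance at most $r$ have angles at distance at most $1$ modulo $2\pi\Z^3$.

Apply Theorem \ref{main} with $\eta=1/2$. Suppose that the solutions associated with two words $w$ and $w'$ stay at distance at most $r$ for $0\leq t\leq nC\epsilon^{-3}$. The two determinations of the angles start within $1/2$ of the origin. By continuity they stay at distance at most $1$ on this interval.

Hence, for $0\leq i\leq n$, the vertex $v_i$ of $\Sigma_w$ is at distance at most $2$ from $\Sigma_{w'}$, and is therefore a vertex of $\Sigma_{w'}$. Its coordinates add up to $2\pi i$, so it is the $i$-th one. It follows that $w_i=w_i'$ for $0\leq i<n$.

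Thus $\K_\epsilon$ contains $3^n$ points which are $r$-separated within the time $nC\epsilon^{-3}$. The entropy is at least $C^{-1}\epsilon^3\log3$.\qed

\end{document}
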